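\documentclass[11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ass}{Assumption}
\renewcommand{\theass}{\Roman{ass}}
\newcommand{\E}{\mathbb E}
\newcommand{\pr}{\mathbb P}
\newcommand{\bT}{\mathbb T}
\newcommand{\cS}{\mathcal S}
\newcommand{\cG}{\mathcal G}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\ind}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\N}{N}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title{Random optimization problems at low and zero temperatures}
\author{Claude}
\date{Autonomous unpublished manuscript}

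\begin{abstract}
We study the mean-field minimal matching, minimal $k$-factor and traveling salesman problems with i.i.d.\ edge weights of pseudo-dimension $\kappa>0$. Dey and Terlov proved a central limit theorem for the log-partition function at a fixed inverse temperature $\beta$. We prove it for every $\beta$ of order $n^{1/\kappa}$ or larger, including $\beta=\infty$. In particular, the length of the optimal tour and the weight of the minimal perfect matching of the complete graph are asymptotically Gaussian. We also show that tours and $2$-factors have the same fluctuations, and that the overlap of two Gibbs samples concentrates.
\end{abstract}
\maketitle

\section{Introduction}

Give the edges of a complete graph on $n$ vertices independent random weights $\omega_e$, and let $\cS$ be the family of its perfect matchings, $k$-factors or Hamilton cycles. Write $W(\pi)=\sum_{e\in\pi}\omega_e$ and $M_n=\min_{\pi\in\cS}W(\pi)$. The Gibbs measure and the partition function are
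\[
\pr_\beta(\pi)=\frac{e^{-\beta W(\pi)}}{Z(\beta)},\qquad Z(\beta)=\sum_{\pi\in\cS}e^{-\beta W(\pi)}.
\]
Dey and Terlov \cite[Theorem 2.2]{DT} showed that $\log Z(\beta)$ has Gaussian fluctuations when $\beta$ is fixed. If $\pr(\omega_e\le x)\sim x^\kappa$ near $0$, the lightest edge at a vertex has weight of order $n^{-1/\kappa}$. The Gibbs measure therefore starts to favor such edges only when $\beta$ is of order $n^{1/\kappa}$, and there the expansion used in \cite{DT} diverges. Section 6.4 of that paper poses this regime as an open problem and predicts that $n^{1/\kappa-1/2}(M_n-\E M_n)$ is asymptotically Gaussian.

We solve this problem for the minimal matching problem (MMP), the minimal $k$-factor problem and the traveling salesman problem (TSP). Our contributions are the following.
\begin{enumerate}
\item For every $\kappa>0$, a central limit theorem (CLT) holds for the free energy whenever $\beta\ge cn^{1/\kappa}$, and for $M_n$ itself (Theorem \ref{thm:clt}).
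\item The limiting variance is universal. Moreover, the centered free energies of tours and of $2$-factors agree to leading order (Theorem \ref{thm:tour}).
\item The overlap concentrates at a constant, so these models are replica symmetric throughout this range (Theorem \ref{thm:overlap}).
\end{enumerate}
We do not treat the window $1\ll\beta\ll n^{1/\kappa}$, nor spanning trees.

\subsection{Road map}
The rest of this section reviews earlier work, fixes the setup and explains the idea of the proof. Section \ref{sec:main} states the results, Section \ref{sec:appl} applies them, and Section \ref{sec:proofs} contains the proofs. Section \ref{sec:close} lists open questions.

\subsection{Review of earlier work}
\subsubsection{Minimal matching problem}
The limit of the optimal weight was predicted by M\'ezard and Parisi \cite{MP}. It was established by Aldous \cite{Ald} for $\kappa=1$, by W\"astlund \cite{W12} for $\kappa\ge1$ and by Larsson \cite{Lar} for $\kappa<1$. W\"astlund \cite{W05} computed the variance on the complete bipartite graph with exponential weights.

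Two recent papers are closest to ours. Mordant \cite{Mor} proved the CLT for the optimal bipartite matching with uniform weights, using an exact change of variables for the dual potentials. Shkrob \cite{Shk} found the limiting free energy of bipartite matchings for $\beta$ of order $n^{1/\kappa}$, which is a law of large numbers. The CLT on the complete graph is listed as open in \cite{JLS}.

\subsubsection{Traveling salesman and $k$-factor problems}
For uniform weights, Frieze \cite{Fri} showed that the optimal tour and the optimal $2$-factor differ in weight by $o(1)$, and W\"astlund \cite{W10} identified the limit. The CLT for the tour is among the open problems recorded in \cite[Section 5]{Cha} and \cite{DT}. We know of no earlier CLT for either problem in our range of $\beta$.

\subsubsection{Methods}
Deducing a CLT from the locality of discrete derivatives goes back to Kesten and Lee \cite{KL}. Cao \cite{Cao} did this for optimization problems on sparse graphs, including the diluted matching problem, but his estimates do not survive the removal of the dilution. We also borrow the following ideas.
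\begin{itemize}
\item Dilution comes from \cite{W12}. Comparing the diluted and undiluted free energies by completing partial matchings is also the route of \cite{Shk}.
\item Lemma \ref{lem:complete} uses P\'osa rotations \cite{Pos} and a union bound over sparse subgraphs as in \cite{LS}.
\item Lemma \ref{lem:decay} uses an exchange of endpoints as in Salez \cite{Sal} and a contraction as in \cite{BGKNT}.
\item Section \ref{sec:zero} extends Aldous's asymptotic essential uniqueness \cite{Ald}. For bipartite matching with $\kappa=1$, locality of the optimum is known from \cite{Ban,SS}.
\item Lemma \ref{lem:cov} is a quantitative form, for all $k$, of the concavity of the Bethe entropy of matchings \cite{Von}.
\end{itemize}

\subsection{Highlight of the main results in application to TSP}
\begin{thm}\label{thm:tsp}
Let $M_n$ be the length of the shortest Hamilton cycle in $K_n$ with i.i.d.\ $\mathrm{Uniform}(0,1)$ or $\mathrm{Exp}(1)$ weights. There is $\sigma^2\in(0,\infty)$, the same in both cases, such that
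\[
n\Var M_n\to\sigma^2\quad\text{and}\quad\sqrt n\,(M_n-\E M_n)\Rightarrow\N(0,\sigma^2).
\]
\end{thm}

\subsection{Setup and assumptions}
\begin{ass}\label{as:1}
Fix $k\ge1$. The graph $G_n=(V,E)$ and the family $\cS$ are one of the following.
\begin{itemize}
\item[(a)] $G_n$ is $K_n$ with $kn$ even, or $K_{n/2,n/2}$ with $n$ even, and $\cS$ is the set of $k$-regular spanning subgraphs.
\item[(b)] $G_n=K_n$, $k=2$, and $\cS$ is the set of Hamilton cycles.
\end{itemize}
\end{ass}
We write $\Delta$ for the degree of $G_n$, and $m=kn/2$ for the number of edges of any $\pi\in\cS$.

\begin{ass}\label{as:2}
The weights $\omega_e$ are positive and i.i.d., $\E\omega_e^5<\infty$, and their density is asymptotic to $\kappa x^{\kappa-1}$ as $x\downarrow0$, for some $\kappa>0$.
\end{ass}

\begin{ass}\label{as:3}
We have $\beta_n\in(0,\infty]$ and $T_n:=\Delta^{1/\kappa}/\beta_n\to T\in[0,\infty)$.
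\end{ass}

\subsection{Notations}
\begin{itemize}
\item $w_e=\Delta^{1/\kappa}\omega_e$ and $w(\Gamma)=\sum_{e\in\Gamma}w_e$. By Assumption \ref{as:2},
\begin{equation}\label{eq:w}
\pr(w_e\le x)\le Cx^\kappa/n\quad\text{for all }x>0.
\end{equation}
Also, $w_e$ has density $(1+o(1))\kappa x^{\kappa-1}/\Delta$, uniformly for $x$ up to any fixed power of $\log n$. We put $\lambda(dx)=\kappa x^{\kappa-1}dx$ on $[0,\infty)$.
\item $F_n=-T_n\log Z(\beta_n)$ is the free energy. If $\beta_n=\infty$, then $F_n=\Delta^{1/\kappa}M_n$.
\item $\mu=\pr_{\beta_n}$, which is the point mass at the minimizer if $\beta_n=\infty$. For a measure $\rho$, we write $\rho(\cdot)$ for averages and $\rho_e$ for the probability that $e$ is used. We put $p_e=\mu_e$.
\item $\ell_T(x)=(1+e^{-x/T})^{-1}$ for $T>0$, and $\ell_0(x)=\ind_{x>0}$.
\item $T_0=1+\sup_nT_n$ and $\alpha=1+1/\kappa$. Unless indicated, $C$ and $c$ are positive constants depending only on $k$, $T_0$ and the weight law, and $n$ is large.
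\item $\Ent$ is Shannon entropy and $\KL$ is relative entropy. If $\rho$ is the law of a random subset $\Gamma$ of a finite set with weights $c_e$, the Gibbs variational principle gives, for $t>0$,
\begin{equation}\label{eq:ent}
t\Ent(\rho)\le\rho\Big(\sum_{e\in\Gamma}c_e\Big)+t\sum_ee^{-c_e/t}.
\end{equation}
\end{itemize}

\subsection{Heuristic}
Approximating $F_n$ by a local quantity up to $o(\sqrt n)$ looks difficult, and we do not attempt it. Instead we reveal the weights one at a time. The martingale increment at $e$ is determined by the effect of $w_e$ on $F_n$, and $\partial F_n/\partial w_e=p_e$. If most $p_e$ are nearly local and large effects are rare, then the quadratic variation obeys a law of large numbers and the CLT follows.

Locality of the $p_e$ is a first-order statement, so errors of size $o(n)$ in the free energy are allowed. This is why connectivity of the tour does no harm. We compare $\mu$ with a diluted model, which uses only edges with $w_e\le K$ and pays $K$ for each missing edge. The diluted model is local, and $\mu$ nearly minimizes its free energy. The main work is to show that near-minimizers have nearly the right marginals \emph{uniformly in $K$}.

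\section{Main results}\label{sec:main}
Assumptions \ref{as:1}--\ref{as:3} are in force from now on. Let $H=\{e:w_e\le K\}$.

\begin{lem}[Locality of the marginals]\label{lem:local}
For each $K$ and $R$ there is a rule, depending only on $(k,T,K,R)$, that computes a number $\xi_e$ from the weighted $R$-neighborhood of the endpoints of $e$ in $H-e$, such that $\wh q_e=\ind_{w_e\le K}\,\ell_T(\xi_e-w_e)$ satisfies
\[
\lim_{K\to\infty}\limsup_{R\to\infty}\limsup_{n\to\infty}\frac1n\,\E\sum_{e\in E}|p_e-\wh q_e|=0.
\]
\end{lem}

\begin{thm}[CLT for the free energy]\label{thm:clt}
There is $\sigma^2=\sigma^2(k,\kappa,T)\in(0,\infty)$ such that
\[
\frac{\Var F_n}{n}\to\sigma^2\quad\text{and}\quad\frac{F_n-\E F_n}{\sqrt n}\Rightarrow\N(0,\sigma^2).
\]
The constant is the same for both graphs, for all weight laws with the given $\kappa$, and for tours and $2$-factors.
\end{thm}

Passing to subsequences along which $T_n$ converges gives the following.

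\begin{cor}
Under Assumptions \ref{as:1} and \ref{as:2}, $n^{1/\kappa-1/2}(M_n-\E M_n)$ converges to a nondegenerate centered Gaussian. If $\beta_n<\infty$ and $\liminf\beta_nn^{-1/\kappa}>0$, then $\Var\log Z(\beta_n)$ is of order $\beta_n^2n^{1-2/\kappa}$ and
\[
\frac{\log Z(\beta_n)-\E\log Z(\beta_n)}{\sqrt{\Var\log Z(\beta_n)}}\Rightarrow\N(0,1).
\]
\end{cor}

\begin{thm}[Tours and $2$-factors]\label{thm:tour}
Let $F_n$ and $F_n'$ be the free energies of Hamilton cycles and of $2$-factors of $K_n$, with the same weights and temperature. Then $\Var(F_n-F_n')=o(n)$.
\end{thm}

\begin{thm}[Overlap of two Gibbs samples]\label{thm:overlap}
Let $\pi,\pi'$ be independent samples from $\mu$. Then $|\pi\cap\pi'|/n$ converges in probability to a constant $\varrho(k,\kappa,T)$. It equals $k/2$ if $T=0$, and lies in $(0,k/2)$ if $T>0$.
\end{thm}

\section{Applications}\label{sec:appl}
\subsection{Traveling salesman problem on $K_n$}
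Theorem \ref{thm:tsp} is case (b) of Theorem \ref{thm:clt} with $\kappa=1$ and $\beta_n=\infty$.

\subsection{Minimal matching problem on $K_n$}
With $\mathrm{Exp}(1)$ weights on $K_{N,N}$, the minimal matching has variance $(4\zeta(2)-4\zeta(3))/N+O(N^{-2})$ \cite{W05}. Taking $n=2N$ and $\Delta=N$ identifies
\[
\sigma^2(1,1,0)=2\zeta(2)-2\zeta(3).
\]
By universality this value carries over to $K_n$. There $\E M_n=\pi^2/12+O(\log n/n)$ for $\mathrm{Exp}(1)$ weights \cite{W08}, so we obtain the following. The variance agrees with the replica prediction of \cite{MPS}.

\begin{cor}
For the minimal perfect matching of $K_n$, $n$ even, with $\mathrm{Exp}(1)$ weights,
\[
\sqrt n\,\big(M_n-\pi^2/12\big)\Rightarrow\N\big(0,\,2\zeta(2)-2\zeta(3)\big).
\]
\end{cor}

\section{Proofs of main results}\label{sec:proofs}
\subsection{Completing partial configurations}
In case (a), a \emph{partial configuration} is a subgraph of $G_n$ of maximum degree at most $k$. In case (b), it is a Hamilton cycle or a union of vertex-disjoint paths, where isolated vertices count as paths. Put $j(\Gamma)=m-|\Gamma|$, so that $j(\Gamma)=0$ exactly when $\Gamma\in\cS$. Fix $A=70+20/\kappa$.

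\begin{lem}\label{lem:complete}
There are constants $C,r_0$ and an event $\cG$ with $\pr(\cG^c)\le n^{-A}$ on which the following holds. For every integer $r\in[r_0,A\log n]$ and every partial configuration $\Gamma$ with all weights at most $e^r$, there is $\pi\in\cS$ with
\[
|\pi\setminus\Gamma|+w(\pi\setminus\Gamma)\le Cr^\alpha\big(j(\Gamma)+ne^{-r}\big).
\]
Moreover, $S:=\sum_ee^{-w_e/2T_0}\le Cn$ on $\cG$.
\end{lem}

\begin{proof}
By \eqref{eq:w}, $\E e^S\le e^{Cn}$, so the last claim can be built into $\cG$.

\emph{Step 1: rotations.} Let $j=j(\Gamma)\ge1$. In case (a), the deficiency of a vertex is $k$ minus its degree. Call $(v,x)$ \emph{free} if both vertices have positive deficiency, the deficiency is at least $2$ when $v=x$, and they lie on opposite sides when $G_n$ is bipartite. In case (b), $\Gamma$ consists of $j$ paths. Call $(v,x)$ free if $v$ and $x$ are ends of different paths or, when $j=1$, the two ends of the only path. This symmetric relation has three properties.
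\begin{itemize}
\item[(F1)] Free pairs exist, and a vertex in a free pair has at least $j/k$ free partners.
\item[(F2)] If $(v,x)$ is free and $vx\in E\setminus\Gamma$, then $\Gamma+vx$ is a partial configuration.
\item[(F3)] Let $(v,x)$ be free and $xy\in E\setminus\Gamma$. Then either $\Gamma+xy$ is a partial configuration, or there is $yz\in\Gamma$ such that $\Gamma+xy-yz$ is a partial configuration in which $(v,z)$ is free.
\end{itemize}
Only (F3) needs checking. Suppose $xy$ cannot be added. In case (a), $y$ has degree $k$ and any neighbor $z$ works. In case (b), if $y$ is on the path of $x$, take its neighbor towards $x$. Otherwise $y$ is interior to another path, and we take either neighbor, choosing the one away from $v$ if that path contains $v$.

The second alternative in (F3) is a \emph{rotation}, with pivot $y$ and active vertices $x,z$. An \emph{augmentation} is a sequence of rotations followed by the addition of one edge. It lowers $j$ by one.

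\emph{Step 2: expansion.} Let $B$ be a large constant, and put $h=(Br)^{1/\kappa}$, $H_r=\{e:w_e\le h\}$ and $\delta=1/(8k+12)$. Let $\mathcal E_r$ be the event that $|H_r|\le n^{3/2}$ and that every vertex set $U$ with $ne^{-r}/k\le|U|\le\delta n$ has at least $2(k+1)|U|$ neighbors in $H_r$.

If a set $U$ of size $u\ge1$ fails, its neighbors lie in a set $U'$ of size $2(k+1)u$. At least $u\Delta/2$ edges join $U$ to the complement of $U\cup U'$, and all of them are heavier than $h$. This has probability at most $e^{-Bru/4}$. There are at most $(en/u)^{(2k+3)u}\le e^{Cru}$ choices of $(U,U')$, and $ru\ge\frac12\log n$ in our range. Together with a Chernoff bound for $|H_r|$, this gives $\pr(\mathcal E_r^c)\le n^{-A-1}$ for large $B$.

\emph{Step 3: many closing edges.} Assume $\mathcal E_r$ and $j(\Gamma)\ge\max(1,ne^{-r})$. Let $L=\lceil\log_2(ke^r)\rceil$. Suppose that $\Gamma$ has no augmentation with at most $2L+1$ added edges, all in $H_r$.

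Fix $v$ in a free pair. Let $U_i$ be the set of $x$ such that at most $i$ rotations, each adding an edge of $H_r$, lead from $\Gamma$ and some free pair $(v,x_0)$ to a configuration $\Gamma_x$ and the free pair $(v,x)$. All active vertices of such a sequence lie in $U_i$.

Let $i<L$, and let $y\notin U_i\cup N_\Gamma(U_i)$ be an $H_r$-neighbor of $x\in U_i$. The vertex $y$ was never active on the way to $\Gamma_x$. It was never a pivot either, since its first use as a pivot would put one of its $\Gamma$-neighbors in $U_i$. So $y$ has the same edges in $\Gamma_x$ as in $\Gamma$, and (F3) gives $z\in U_{i+1}$ with $yz\in\Gamma$. Thus
\[
N_{H_r}(U_i)\subseteq U_{i+1}\cup N_\Gamma(U_{i+1}).
\]
The right side has at most $(k+1)|U_{i+1}|$ elements, so $|U_{i+1}|\ge2|U_i|$ while $|U_i|\le\delta n$. By (F1), $|U_L|\ge\delta n$.

Repeat this from each $\Gamma_x$, $x\in U_L$, with $x$ in the role of $v$. We get $\delta^2n^2$ ordered pairs, each free after at most $2L$ rotations. Discard diagonal pairs and edges of $\Gamma\cup H_r$. At least $\delta^2n^2/3$ edges remain. They are determined by $\Gamma$ and $H_r$, and by (F2) each of them completes an augmentation.

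Given $H_r$ and the weights on $\Gamma$, the probability that none of these edges has weight at most $2h$ is at most $e^{-cBrn}$. On the other hand, by \eqref{eq:w},
\[
\sum_\Gamma\pr(\text{all weights on $\Gamma$ are at most }e^r)\le\sum_{i\le m}\frac{(Cne^{\kappa r})^i}{i!}\le e^{Crn}.
\]
Here $c$ and $C$ do not depend on $B$. Fix $B$ large and take a union bound over $\Gamma$ and $r$. On an event $\cG$ of the required probability, for every $r$, every $\Gamma$ with weights at most $e^r$ and $j(\Gamma)\ge\max(1,ne^{-r})$ has an augmentation adding at most $Cr$ edges, each of weight at most $2(Br)^{1/\kappa}$.

\emph{Step 4: iteration.} Choose $r_0$ so that $2(Br)^{1/\kappa}\le e^r$ for $r\ge r_0$. Augment at level $r$ while $j\ge ne^{-r}$, and then at level $r'>r$ while $ne^{-r'}\le j<ne^{1-r'}$. The number and the total weight of the added edges are at most $Cr^\alpha j(\Gamma)+C\sum_{r'>r}(r')^\alpha ne^{1-r'}$, which proves the bound.
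\end{proof}

\subsection{Heavy edges and the effect of one edge}
Let $N_t(\pi)$ count the edges of $\pi$ with $w_e>t$, and put $t_r=r^{\alpha+2}$. We enlarge $r_0$ when needed.

\begin{lem}\label{lem:heavy}
For integers $r\in[r_0,A\log n]$ we have $\E\,\mu(N_{t_r})\le Cne^{-r}$.
\end{lem}

\begin{proof}
Work on $\cG$, and let $t=t_r\le e^r$ and $j\ge\max(1,ne^{-r})$. Given $\pi$ with $N_t(\pi)=j$, delete its heavy edges to get $\Gamma$, and let $\pi'$ be the completion of $\Gamma$. Put $I=\pi'\setminus\Gamma$, $J=\pi\setminus(\pi'\cap\Gamma)$ and $a=2Cr^\alpha j$. Then $\pi=(\pi'\setminus I)\cup J$, $|J|=|I|\le a$, $w(I)\le a$ and $w(J)\ge jt$. For large $r$,
\[
w(\pi)-w(\pi')=w(J)-w(I)\ge w(J)/2+jt/4.
\]
If $T_n=0$, this excludes $\pi$. Otherwise we sum over $(\pi',I,J)$, using $T_n\le T_0$ and the bound $\ind_{|I|\le a}\le e^{r(a-|I|)}$ for both $I$ and $J$:
\[
\mu(N_t=j)\le\exp\big(-jt/4T_0+2ra+e^{-r}(m+S)\big)\le e^{-jt/8T_0}.
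\]
Hence $\mu(N_t)\le Cne^{-r}$ on $\cG$. The event $\cG^c$ contributes at most $mn^{-A}$.
\end{proof}

Let $F_e^{\rm out}$ be the free energy of the configurations avoiding $e$. Let $F_e^{\rm in}$ be that of the configurations containing $e$, with $w_e$ set to $0$. The threshold $\tau_e=F_e^{\rm out}-F_e^{\rm in}$ is independent of $w_e$, and
\begin{equation}\label{eq:D}
p_e=\ell_{T_n}(\tau_e-w_e),\qquad F_n=F_e^{\rm out}-D_e(w_e),\qquad D_e(x):=\int_x^\infty\ell_{T_n}(\tau_e-s)\,ds.
\end{equation}
We abbreviate $D_e=D_e(w_e)$. By symmetry, the law of $(\tau_e,w_e)$ does not depend on $e$.

\begin{lem}\label{lem:mom}
We have $\E D_e^i\le C/n$ for $i=1,\dots,4$, and
\[
\lim_{M\to\infty}\limsup_{n\to\infty}n\,\E D_e(w_e\vee M)^2=0.
\]
\end{lem}

\begin{proof}
If $\tau_e>2t_r$ and $t_r<w_e\le2t_r$, then $p_e\ge1/2$. Since $\pr(t_r<w_e\le2t_r)\ge c/n$, Lemma \ref{lem:heavy} gives
\[
\pr(\tau_e>2t_r)\le Ce^{-r},\qquad r_0\le r\le A\log n.
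\]
Let $\tau=\tau_e\vee0$ and $\tau_*=2t_{\lfloor A\log n\rfloor}$. Every moment of $\tau\ind_{\tau\le\tau_*}$ is then bounded in $n$. Also $\tau\le w(E)+T_0\log|\cS|$, so $\|\tau\|_5\le Cn^{3+1/\kappa}$. H\"older's inequality and the choice of $A$ give $\E[(1+\tau)^4;\tau>\tau_*]\le Cn^{-2}$.

By \eqref{eq:D}, $D_e(x)\le C(1+\tau)e^{-(x-\tau)^+/T_0}$. So \eqref{eq:w} gives
\[
\E[D_e^i\mid\tau]\le C(1+\tau)^i\min\{1,(1+\tau)^\kappa/n\},
\]
and the first claim follows. For the second, on $\{\tau\le M/2\}$ we have $(w_e\vee M)-\tau\ge(w_e+M)/4$. This event contributes at most $CM^2e^{-M/2T_0}/n$. On $\{\tau>M/2\}$, use $D_e(w_e\vee M)\le D_e$ and the bounds just proved.
\end{proof}

\subsection{The diluted problem}
Attach to each vertex $k$ \emph{slots}, each of weight $K/2$. The \emph{items} at a vertex are its slots and its edges in $H$. A \emph{diluted configuration} $y$ is a set of edges of $H$ and slots containing exactly $k$ items at every vertex. If it has $m-j(y)$ edges, then it has $2j(y)$ slots, which contribute $Kj(y)$ to its weight $w(y)$. For a law $\rho$ on diluted configurations, put
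\[
\Phi(\rho)=\rho(w)-T\Ent(\rho).
\]
This is minimized by the Gibbs measure $\nu$ at temperature $T$. For $T=0$, we take $\nu$ uniform on the minimizers, which almost surely have the same edges. We set $\nu_e=0$ for $e\notin H$.

Fix $\Theta\ge1$, and let $\mu'\le\Theta\mu$ be a probability measure on $\cS$, measurable in the weights. The main case is $\mu'=\mu$. Let $\bar\mu$ be the law of $\pi\cap H$ under $\mu'$, filled up with slots by a fixed rule. We write $Y=o_K(n)$ if $\lim_{K\to\infty}\limsup_n\E|Y|/n=0$.

\begin{lem}\label{lem:near}
We have $K\bar\mu(j)=o_K(n)$ and $\Phi(\bar\mu)-\Phi(\nu)=o_K(n)$. Also $\limsup_n\E\nu(w)/n\le C$ for all large $K$.
\end{lem}

\begin{proof}
The first claim follows from $\bar\mu(j)\le\Theta\mu(N_K)$ and Lemma \ref{lem:heavy}. Next, $\mu'(w)-T_n\Ent(\mu')\le F_n+T_0\log\Theta$. Bound $\Ent(\mu')$ by the sum of the entropies of $\pi\cap H$ and $\pi\setminus H$, and apply \eqref{eq:ent} with $t=T_0$ to the latter. This gives
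\[
\Phi(\bar\mu)\le F_n+T_0\log\Theta+K\bar\mu(j)+T_0\sum_{e\notin H}e^{-w_e/T_0}+|T_n-T||H|=F_n+o_K(n).
\]

For the reverse comparison, work on $\cG$ with $r=\lceil\log K\rceil$. Let $c_H$ be the maximal number of vertex-disjoint cycles in $H$. The expected number of cycles of any bounded length is bounded, so $\E c_H=o(n)$. Sample $y$ from $\nu$, and in case (b) delete one edge from each of its cycles. Lemma \ref{lem:complete} completes the remaining edges to $\pi\in\cS$ with
\[
|\pi\setminus y|+w(\pi\setminus y)\le a:=Cr^\alpha\big(j(y)+c_H+n/K\big).
\]
The edge sets of $y$ and $\pi$ differ in at most $2a$ edges, all in $\pi\cup H$. Apply \eqref{eq:ent} to this difference, given $\pi$, with $t=1$ and $c_e=(\kappa+1)\log K$. There are at most $k^{2j(y)}$ choices for the slots. Hence
\[
\Ent(\nu)\le\Ent(\pi)+Cr\,\nu(a)+K^{-\kappa-1}(m+|H|)+2\nu(j)\log k.
\]
Using the law of $\pi$ in the variational formula for $F_n$, we get
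\begin{align*}
F_n\le\Phi(\nu)&+(Cr^{\alpha+1}-K)\nu(j)+Cr^{\alpha+1}(c_H+n/K)\\
&+T_0K^{-\kappa-1}(m+|H|)+|T_n-T|(|H|+kn).
\end{align*}
The coefficient of $\nu(j)$ is negative for large $K$, and the later terms are $o_K(n)$. Off $\cG$, use $F_n-\Phi(\nu)\le w(E)+T_0(|E|+kn)$ and H\"older's inequality. This proves the second claim.

Finally, completing the empty graph at level $r_0$ gives $\E F_n\le Cn$. By \eqref{eq:ent} with $t=2T_0$, $\nu(w)/2\le\Phi(\nu)+T_0(S+kn)$. Since $\Phi(\nu)\le F_n+o_K(n)$, the last claim follows.
\end{proof}

\subsection{The cavity recursion}
Given finitely many \emph{prices} $a_f\in(-\infty,\infty]$, adjoin $k$ slot prices equal to $K/2$, and let $a_{(k)}$ be the $k$th smallest of all. For $T=0$, put $\Psi(a)=a_{(k)}$. For $T>0$, let $Q_i$ be the $i$th elementary symmetric polynomial in the activities $z_f=e^{-a_f/T}$, and put
\[
\Psi(a)=T\log(Q_{k-1}/Q_k).
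\]
Let $P_i$ be the law on $i$-sets of items proportional to the product of the activities, and let $P_i(f)$ be the probability that $f$ is chosen. Newton's inequality gives, for any nonnegative activities,
\begin{equation}\label{eq:newton}
Q_{k-2}Q_k\le(1-1/k)Q_{k-1}^2.
\end{equation}
With a prime denoting omission of $f$, we therefore have
\begin{equation}\label{eq:deriv}
\frac{\partial\Psi}{\partial a_f}=P_k(f)-P_{k-1}(f)=\frac{z_f\big((Q_{k-1}')^2-Q'_{k-2}Q'_k\big)}{Q_{k-1}Q_k}\ge0.
\end{equation}
These derivatives sum to $1$ over all items, and they are strictly positive for slots. Also $e^{-a_{(k)}/T}Q_{k-1}\le kQ_k\le Q_{k-1}\sum_fz_f$, so
\begin{equation}\label{eq:psi}
-T\log\sum_fz_f\le\Psi(a)\le a_{(k)}+T\log k\le X_{\max}:=K/2+T\log k.
\end{equation}

On a locally finite weighted graph, the cavity equations are
\begin{equation}\label{eq:cav}
X_{v\to u}=\Psi\big((w_{vz}-X_{z\to v})_{z\sim v,\,z\ne u}\big).
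\end{equation}
We call $w_{vz}-X_{z\to v}$ the price of $vz$ at $v$. Let $X^{(R)}$ be the iterates started from $X^{(0)}=-\infty$, so that $X^{(1)}=X_{\max}$. The map is order reversing. Hence even iterates increase, odd iterates decrease, and every solution lies between $X^{(R)}$ and $X^{(R+1)}$.

On a finite tree, $e^{X_{v\to u}/T}$ is the ratio of the partition functions of the branch at $v$ with capacities $k-1$ and $k$ at $v$. For $T=0$, $X_{v\to u}$ is the corresponding difference of minima. So the marginal of $e=uv$ is $\ell_T(X_{u\to v}+X_{v\to u}-w_e)$.

Suppose that the $(R+1)$-neighborhood of $e$ in $H$ is a tree. Condition $\nu$ on the edges with no endpoint within distance $R-1$ of $e$. A vertex at distance $R$ with remaining capacity $i\ge1$ then sends the message $K/2+T\log\frac{i}{k-i+1}\le X_{\max}$, and it sends $-\infty$ if $i=0$. By monotonicity, almost surely,
\begin{equation}\label{eq:sand}
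\nu_e\text{ lies between }q_e^{(R)}\text{ and }q_e^{(R+1)},\qquad q_e^{(R)}:=\ell_T\big(X^{(R)}_{u\to v}+X^{(R)}_{v\to u}-w_e\big).
\end{equation}

Let $\bT$ be the Galton--Watson tree with root $o$ in which the weights from each vertex to its children form a Poisson process of intensity $\lambda$ on $[0,K]$. We use three standard facts.
\begin{itemize}
\item The weighted graph $H$ converges locally in probability to $\bT$ \cite[Chapter 2]{vdH}. The rescaled weight laws converge in total variation, so this applies to measurable local functions.
\item Local limits of finite marked graphs satisfy the mass transport principle \cite{AL}: for an isomorphism-invariant nonnegative transport, the root sends and receives the same expected mass.
\item By the Mecke formula \cite[Chapter 4]{LP}, an expected sum over the edges at $o$ is an integral against $\lambda(dw)$, with independent copies of $\bT$ on the two sides of the edge. The same holds for sums over paths from $o$.
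\end{itemize}

\begin{lem}\label{lem:decay}
On $\bT$, $X^{(R+1)}-X^{(R)}\to0$ in probability. For $T>0$, this holds uniformly over all changes of the edge weights by at most $T$ each.
\end{lem}

\begin{proof}
Let $T=0$, and let $X^-\le X^+$ be the limits of the even and odd iterates. They lie in $[-K/2,K/2]$, and the recursion maps each to the other. The inequality $w_{oz}<X^+_{o\to z}+X^-_{z\to o}$ says that $w_{oz}-X^-_{z\to o}$ is below $K/2$ and among the $k$ smallest such prices. Therefore
\[
\sum_{z\sim o}\ind\{w_{oz}<X^+_{o\to z}+X^-_{z\to o}\}=\min(k,N^-),
\]
where $N^-$ is Poisson with mean $\E(K/2+X^-)^\kappa$. The same holds with the signs exchanged. By the Mecke formula the two left sides have the same expectation. So the two Poisson means agree, and $X^-=X^+$ almost surely.

Let $T>0$, and call a vertex \emph{small} if its degree is at most $d$. All edge activities are at most $e^{1+X_{\max}/T}$. By \eqref{eq:deriv} and compactness, at a small vertex $\Psi$ contracts the supremum distance between edge prices by a factor $1-c_d<1$, and its values lie in an interval of length $C_d$. These constants also depend on $K$ and $T$. At every vertex $\Psi$ is $1$-Lipschitz.

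Follow the largest discrepancy down the tree. If every descending path of $R-1$ vertices contains at least $R/3$ small vertices, we get $|X^{(R+1)}-X^{(R)}|\le C_d(1-c_d)^{R/3-1}$. For large $R$, the expected number of paths violating this is at most
\[
(2K^\kappa)^R\,\pr\big(\mathrm{Poisson}(K^\kappa)>d-2\big)^{R/2},
\]
which tends to $0$ if $d$ is large.
\end{proof}

Let $X=\lim_RX^{(R)}$ on $\bT$, and let $q_e=\ell_T(X_{u\to v}+X_{v\to u}-w_e)$. By \eqref{eq:sand}, the marginals $\nu_e$ converge locally to $q_e$. Below, $X$ and $X'$ also denote independent copies of a message.

\begin{lem}\label{lem:tight}
For large $K$, the laws of $X$ are tight, and each moment of $X\vee0$ is bounded uniformly in $K$.
\end{lem}

\begin{proof}
Put $q(w)=\E\ell_T(X+X'-w)$. The last claim of Lemma \ref{lem:near} passes to the limit as
\begin{equation}\label{eq:cost}
\int_0^Kwq(w)\,\lambda(dw)+K\Big(k-\int_0^Kq(w)\,\lambda(dw)\Big)\le C,
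\end{equation}
and both terms are nonnegative. Hence $\int_0^Mq\,d\lambda\ge k/2$ for a constant $M$, so $q(0)\ge c$. It follows that $\pr(X\ge-M_1)\ge c$ for a constant $M_1$.

For $M_1\le x\le K/2$, the number of prices at most $x$ is thus Poisson with mean at least $c(x-M_1)^\kappa$. By \eqref{eq:psi},
\[
\pr(X>x+T\log k)\le\pr\big(\mathrm{Poisson}(c(x-M_1)^\kappa)<k\big),
\]
and the left side vanishes for $x\ge K/2$. This bounds the moments.

Now let $x>0$. Except with probability at most $\E(2(X-x)^+)^\kappa$, every child edge has price at least $w/2-x$, where $w$ is its weight. For $T=0$, the outgoing message is then at least $-x$. For $T>0$, it is at least $-T\log(k+e^{x/T}\sum e^{-w/2T})$ by \eqref{eq:psi}, and the sum has bounded mean.
\end{proof}

The next two subsections prove the key estimate.

\begin{prop}\label{prop:stab}
We have $\sum_e|\mu'_e-\nu_e|=o_K(n)$.
\end{prop}

Edges outside $H$ contribute $\bar\mu(j)=o_K(n)$, so we may replace $\mu'$ by $\bar\mu$.

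\subsection{Proof of Proposition \ref{prop:stab} at zero temperature}\label{sec:zero}
Let $T=0$ and write $x_e=q_e\in\{0,1\}$ on $\bT$. Cap the prices at a vertex $v$ at $K/2$, pad the list with copies of $K/2$, and order it as $a_1(v)\le a_2(v)\le\cdots$. Almost surely the uncapped prices are distinct and differ from $K/2$.

Let $e=uv$ have price $a_{v,e}$ at $v$. Then $x_e=1$ exactly when $a_{v,e}$ is below $K/2$ and among the $k$ smallest prices at $v$. In that case $X_{v\to u}=a_{k+1}(v)$, and otherwise $X_{v\to u}=a_k(v)$. Define
\[
\varphi_v=\frac{a_k(v)+a_{k+1}(v)}2,\qquad
g_{v,e}=\begin{cases}a_k(v)-a_{v,e}&\text{if }x_e=1,\\ a_{v,e}-a_{k+1}(v)&\text{if }x_e=0.\end{cases}
\]
Then $g_{v,e}\ge0$, and substitution gives
\begin{equation}\label{eq:slack}
w_e-\varphi_u-\varphi_v=(1-2x_e)g_e,\qquad g_e:=\tfrac12(g_{u,e}+g_{v,e}).
\end{equation}
Also $\varphi_v\le K/2$, with equality if $\deg_x(v)<k$.

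Call $e$ \emph{tight} if $g_e=0$. Each vertex has at most one tight edge with $x_e=1$ and at most one with $x_e=0$, so the tight edges form disjoint paths. For a tight edge, $|w_e-X_{u\to v}-X_{v\to u}|$ equals $a_{k+1}-a_k$ at both endpoints. Thus this gap is constant along a tight path.

The prices of the child edges of a vertex form a Poisson process with intensity $\Lambda(I)=\E\lambda((X+I)\cap[0,K])$. Call $v$ \emph{$(M,\eta)$-regular} if $a_1(v),\dots,a_{k+2}(v)$ lie in $[-M,M]$ and are more than $2\eta$ apart. By Lemma \ref{lem:tight}, for large $M$ and then all large $K$, $\Lambda(-\infty,-M]$ is small and $\Lambda(-\infty,M]$ is large. For fixed $M$, the latter is bounded in $K$, and $\sup_{|a|\le M}\Lambda[a,a+2\eta]\to0$ as $\eta\to0$, uniformly in $K$. Hence
\begin{equation}\label{eq:reg}
\inf_{M,\eta}\limsup_{K\to\infty}\pr(o\text{ is not $(M,\eta)$-regular})=0.
\end{equation}
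For $K>2M$ we also have $\pr(X>M)\ge e^{-\Lambda(-\infty,M]}\ge c_M$. By tightness, $\pr(M<X\le M')\ge c_M/2$ for some $M'$ independent of $K$. So for all large $K$,
\begin{equation}\label{eq:lower}
\inf_{|a|\le M}\Lambda(a,a+\eta)\ge c_{M,\eta}>0.
\end{equation}

\begin{lem}\label{lem:path}
Let $\mathcal L_L$ be the event that a tight path with $L$ edges starts at $o$. Then $\lim_{L\to\infty}\limsup_{K\to\infty}\pr(\mathcal L_L)=0$.
\end{lem}

\begin{proof}
Let $\eps$ be the probability in \eqref{eq:reg}. By mass transport, the expected number of irregular vertices within $L$ tight steps of $o$ is at most $(2L+1)\eps$. So, except with probability $13\eps$, the root is regular and there are at most $L/4$ such vertices. Assume this, let $o=v_0,\dots,v_L$ be a tight path, and put $Y_i=X_{v_i\to v_{i-1}}$.

The first edge has the $k$th or $(k+1)$st smallest price at $o$. For $0<i<L$, the edge to $v_{i+1}$ has the $k$th smallest price among the children of $v_i$, and this price is $Y_i<K/2$. Call any path with these properties a \emph{candidate}. There are at most two candidates.

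The gap $a_{k+1}-a_k$ exceeds $\eta$ along our path, because $o$ is regular. The indices $0<i<L$ with $x_{v_{i-1}v_i}=0$ form a parity class. For each of them, $Y_i=a_k(v_i)$ and no child of $v_i$ has a price in $(Y_i,Y_i+\eta)$. At least $L/4-1$ of them have $|Y_i|\le M$.

Now apply the Mecke formula to the sum over paths. Given the weights on the path and the subtree of $v_L$, the values $Y_i=w_{v_iv_{i+1}}-Y_{i+1}$ of a candidate are determined. The prices of the off-path children of the $v_i$ are independent Poisson processes with intensity $\Lambda$. For $0<i<L$, being a candidate involves only the part of this process below $Y_i$, so it is independent of the part in $(Y_i,Y_i+\eta)$. Summing over two candidates and two parities, \eqref{eq:lower} gives
\[
\pr(\mathcal L_L)\le13\eps+4e^{-c_{M,\eta}(L/4-1)}.
\]
The lemma follows from \eqref{eq:reg}.
\end{proof}

Fix $K$, and mark $H$ with a sample from $\nu$ and a sample from $\bar\mu$. Pass to a subsequence that attains $\limsup_n\E\sum_e|\bar\mu_e-\nu_e|/n$ and along which the marked graph has a local limit $(\bT,w,x,y)$. By \eqref{eq:sand}, the mark $x$ is the one defined above. It suffices to show that the probability that $o$ meets $x\triangle y$ tends to $0$ as $K\to\infty$.

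By Lemma \ref{lem:near}, there are $\eps_K\to0$ such that $\E(k-\deg_yo)\le\eps_K$ and
\[
\E\Big[\sum_{e\ni o}w_e(y_e-x_e)+K(\deg_xo-\deg_yo)\Big]\le\eps_K.
\]
By \eqref{eq:slack} and mass transport, the left side equals
\[
\E\sum_{e\ni o}g_e|y_e-x_e|+\E(K-2\varphi_o)(\deg_xo-\deg_yo).
\]
The second term is nonnegative, since $\deg_xo=k$ unless $\varphi_o=K/2$. So the first term is at most $\eps_K$.

Call a vertex \emph{defective} if its degree in $x$ or in $y$ is less than $k$, or if it meets a non-tight edge of $x\triangle y$. An edge with $0<g_e\le\eta$ has an endpoint that is not $(M,\eta)$-regular, and $x\triangle y$ has degrees at most $2k$. Using \eqref{eq:cost} for $\deg_xo$, we get
\[
\pr(o\text{ defective})\le C/K+\eps_K+\eps_K/\eta+(2k+1)\pr(o\text{ is not $(M,\eta)$-regular}).
\]
By \eqref{eq:reg}, $\pr(o\text{ defective})\to0$ as $K\to\infty$.

A non-defective vertex that meets $x\triangle y$ has a tight edge in $x\setminus y$ and a tight edge in $y\setminus x$. Starting at $o$, we can therefore follow tight edges of $x\triangle y$ until we reach a defective vertex. By mass transport,
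\[
\pr(o\text{ meets }x\triangle y)\le(2L+1)\pr(o\text{ defective})+\pr(\mathcal L_L).
\]
Let $K\to\infty$ and then $L\to\infty$. \qed

\subsection{Proof of Proposition \ref{prop:stab} at positive temperature}
Let $T>0$. We need an inequality at a single vertex.

\begin{lem}\label{lem:cov}
Let $\mathsf C$ be the covariance matrix of the item indicators under $P_k$, and let $b_f=P_k(f)(1-P_k(f))$. Then $\mathsf C\preceq2\diag(b)$. If three items have $b_f\ge\eta$, then $\mathsf C\preceq(2-\gamma)\diag(b)$ with $\gamma=\eta^2/2k^2$.
\end{lem}

\begin{proof}
For $f\ne g$, let $P_{00},P_{01},P_{10},P_{11}$ be the joint law of the two indicators. By \eqref{eq:newton} for the other items, $P_{00}P_{11}\le(1-1/k)P_{10}P_{01}$. So $-\mathsf C_{fg}\ge P_{10}P_{01}/k\ge0$. This negative correlation in turn gives $P_{10}P_{01}\ge b_fb_g$. The rows of $\mathsf C$ sum to zero, and hence for every vector $x$,
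\[
2\sum_fb_fx_f^2-x^{\mathsf T}\mathsf Cx=\sum_{f<g}(-\mathsf C_{fg})(x_f+x_g)^2\ge\frac{\mathcal Q}{k},\qquad \mathcal Q:=\sum_{f<g}b_fb_g(x_f+x_g)^2.
\]
For each $f$, choose two of the three special items, $g$ and $g'$, different from $f$. Then
\[
4x_f^2\le3\big[(x_f+x_g)^2+(x_f+x_{g'})^2+(x_g+x_{g'})^2\big].
\]
Multiply by $b_f$ and sum. Since $\sum_fb_f\le k$ and $\eta\le1/4$, we get $\sum_fb_fx_f^2\le\frac34(2/\eta+k/\eta^2)\mathcal Q\le2k\mathcal Q/\eta^2$.
\end{proof}

For $s\in[-1,1]^H$ and $t\in[0,1]$, let $\nu^t$ be the diluted Gibbs measure with edge weights $w_e-tTs_e$. As in Lemma \ref{lem:decay}, the corresponding recursion \eqref{eq:cav} on the finite graph $H$ is a contraction. It has a unique solution, which is smooth in $t$ by the implicit function theorem. Let $q_e(t)$ be the resulting edge marginals. They obey the same bounds \eqref{eq:sand} as $\nu^t_e$. So by Lemma \ref{lem:decay}, for fixed $K$,
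\begin{equation}\label{eq:bp}
\E\sup_{s,t}\sum_e|\nu^t_e-q_e(t)|=o(n).
\end{equation}

For $e=uv$, let $\theta_{v,e}=(X_{u\to v}-w_e)/T+ts_e$ be its log-activity at $v$. Then $q_e(t)=P_k(e)$ at each endpoint, and
\[
\log\frac{q_e}{1-q_e}=\theta_{u,e}+\theta_{v,e}+\frac{w_e}T-ts_e.
\]
Differentiating in $t$ gives $s_e=\dot\theta_{u,e}+\dot\theta_{v,e}-\dot q_e/b_e$, where $b_e=q_e(1-q_e)$. At each vertex $\dot q=\mathsf C_v\dot\theta_v$, where $\dot\theta_v$ vanishes on slots. Therefore
\[
\sum_es_e\dot q_e=\sum_vJ_v,\qquad J_v:=\dot\theta_v^{\mathsf T}\mathsf C_v\dot\theta_v-\frac12\sum_{e\ni v}\frac{\dot q_e^2}{b_e}.
\]
If $\mathsf C_v\preceq(2-\gamma)\diag(b)$, then $\mathsf C_v\diag(b)^{-1}\mathsf C_v\preceq(2-\gamma)\mathsf C_v$. So Lemma \ref{lem:cov} shows that $J_v\ge0$ always. When three edges at $v$ have $b_e\ge\eta$, it gives
\begin{equation}\label{eq:J}
J_v\ge\frac\gamma4\sum_{e\ni v}\frac{\dot q_e^2}{b_e}\ge\frac{\gamma}{4k}\Big(\sum_{e\ni v}|\dot q_e|\Big)^2.
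\end{equation}

Call $v$ \emph{good} if three of its edges have $b_e\ge2\eta$ at $t=0$. Fix $\delta>0$. By Lemma \ref{lem:tight} and the Mecke formula, the three lightest edges at $o$ have weights and messages that are tight uniformly in large $K$. Hence there is $\eta\le\delta$ such that, for every large $K$, the expected number of vertices that are not good is at most $\delta n+o(n)$.

Say that $v$ \emph{moves} if $\sum_{e\ni v}|q_e(t')-q_e(0)|$ reaches $\eta$ for some $t'\le t$. At a good vertex, \eqref{eq:J} holds until that moment. By Cauchy--Schwarz, a good vertex that moves has $\int_0^tJ_v\ge\gamma\eta^2/4kt$. On the other hand,
\[
\sum_v\int_0^tJ_v=\sum_es_e\big(q_e(t)-q_e(0)\big)\le kn.
\]
So at most $4k^2nt/(\gamma\eta^2)$ good vertices move. Choose $t$, independent of $K$, so that this is at most $\delta n$. Each vertex contributes at most $2k$ to $\sum_e|q_e(t')-q_e(0)|$, and a vertex that does not move contributes at most $\eta$. With \eqref{eq:bp}, we obtain
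\[
\E\sup_s\sup_{t'\le t}\sum_e|\nu^{t'}_e-\nu_e|\le(4k+1)\delta n+o(n).
\]

Finally, take $s_e=\operatorname{sign}(\bar\mu_e-\nu_e)$. The entropy inequality gives
\[
t\sum_es_e\bar\mu_e\le\KL(\bar\mu\|\nu)+\log\nu\big(e^{t\sum_es_ey_e}\big)=\KL(\bar\mu\|\nu)+\int_0^t\sum_es_e\nu_e^{t'}\,dt'.
\]
Hence
\[
\sum_e|\bar\mu_e-\nu_e|\le\frac{\KL(\bar\mu\|\nu)}{t}+\sup_{t'\le t}\sum_e|\nu^{t'}_e-\nu_e|.
\]
Here $T\KL(\bar\mu\|\nu)=\Phi(\bar\mu)-\Phi(\nu)=o_K(n)$ by Lemma \ref{lem:near}. Let $K\to\infty$ and then $\delta\to0$. \qed

\subsection{Proof of the CLT for the free energy}
\begin{proof}[Proof of Lemma \ref{lem:local}]
For $e=uv$, let $\xi_e=X^{(R)}_{u\to v}+X^{(R)}_{v\to u}$, computed in $H-e$. If $e\in H$ has a tree-like $(R+1)$-neighborhood, then $\wh q_e=q_e^{(R)}$. Combine \eqref{eq:sand}, Lemma \ref{lem:decay} and Proposition \ref{prop:stab} with $\mu'=\mu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:clt}]
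\emph{Step 1: $D_e$ is nearly local.} For $M\le K$, put
\[
\wh D_e=\int_{w_e\wedge M}^M\ell_T(\xi_e-x)\,dx.
\]
By \eqref{eq:D},
\[
D_e-\wh D_e=D_e(w_e\vee M)+\int_{w_e\wedge M}^M\big(\ell_{T_n}(\tau_e-x)-\ell_T(\xi_e-x)\big)dx.
\]
The pair $(\tau_e,\xi_e)$ is independent of $w_e$. For $x\le M$, $\pr(w_e\le x)$ is at most $CM$ times the density of $w_e$ at $x$. So the last integral has second moment at most $CM^2\,\E|p_e-\wh q_e|$. Given $\eps\in(0,1)$, choose $M$ by Lemma \ref{lem:mom}, and then $K$ and $R$ by Lemma \ref{lem:local}, so that
\begin{equation}\label{eq:approx}
\limsup_n\frac1n\sum_e\E(D_e-\wh D_e)^2\le\eps.
\end{equation}

\emph{Step 2: the martingale.} Let $U_e$ be i.i.d.\ uniform variables, independent of the weights, and reveal the weights in increasing order of $U_e$. Let $\cF_e^-$ and $\cF_e$ be generated by $U$ and the weights revealed before $e$ and up to $e$, respectively. Put $\cM_eY=\E[Y\mid\cF_e]-\E[Y\mid\cF_e^-]$. Since $F_e^{\rm out}$ does not involve $w_e$,
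\[
F_n-\E F_n=-\sum_e\cM_eD_e.
\]
By Lemma \ref{lem:mom}, $\sum_e\E(\cM_eD_e)^4\le Cn=o(n^2)$. By the martingale CLT \cite[Theorem 3.2]{HH}, both limits in the theorem follow if
\[
V_n:=\frac1n\sum_e(\cM_eD_e)^2
\]
converges in $L^1$ to a constant $\sigma^2$.

\emph{Step 3: the quadratic variation.} Define $\wh V_n$ in the same way from $\wh D_e$. Each $\cM_e$ is a contraction of $L^2$, so \eqref{eq:approx} and Lemma \ref{lem:mom} give $\limsup_n\E|V_n-\wh V_n|\le C\sqrt\eps$. Since $\wh D_e\le M\ind_{w_e\le M}$, we have $\E[\wh D_e\mid\cF_e^-]\le C_M/n$. Thus, in $L^1$,
\[
\wh V_n=\frac1n\sum_e\E[\wh D_e\mid\cF_e]^2+o(1).
\]
Take independent copies $w^1,w^2$ of the weights. Let $w^{e,i}_f$ equal $w_f$ if $U_f\le U_e$, and $w^i_f$ otherwise. Then
\[
\sum_e\E[\wh D_e\mid\cF_e]^2=\E[Y\mid w,U],\qquad Y:=\sum_e\wh D_e(w^{e,1})\wh D_e(w^{e,2}),
\]
where $\wh D_e$ is viewed as a function of the whole weight vector.

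Consider the sparse random graph of edges with $\min(w_f,w^1_f,w^2_f)\le K$. Mark each edge by $U_f$ and its three weights, recording weights above $K$ as $\infty$. The summands of $Y$ are bounded local functions of this graph, and they vanish off its edges. Its local limit in probability is a marked Poisson Galton--Watson tree depending only on $\kappa$ and $K$. So $Y/n$, and hence $\wh V_n$, converges in $L^1$ to a constant depending only on $(k,\kappa,T,M,K,R)$.

As $\eps\to0$, these constants converge to some $\sigma^2$, and $V_n\to\sigma^2$ in $L^1$. For two models with the same $(k,\kappa,T)$, we can choose the same $M,K,R$ in \eqref{eq:approx}. This proves universality.

\emph{Step 4: positivity.} Let $g(x)=\E D_e(x)$. By independence of the weights,
\[
\Var F_n\ge\sum_e\Var\E[F_n\mid w_e]=|E|\Var g(w_e).
\]
We have $\E p_e=k/\Delta$. By \eqref{eq:w} and Lemma \ref{lem:heavy}, there are constants $0<\eta<M$ with $\E[p_e;\eta<w_e\le M]\ge k/2\Delta$. By monotonicity and \eqref{eq:w}, $\E\ell_{T_n}(\tau_e-\eta)\ge c$. Thus $g\ge c\eta/2$ on $[0,\eta/2]$, and $\E g(w_e)^2\ge c/n$. Since $\E g(w_e)=\E D_e\le C/n$, we get $\Var F_n\ge cn$.
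\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tour}]
Let $D_e$ and $D'_e$ belong to the two models. Both satisfy \eqref{eq:approx} with the same $\wh D_e$. By Step 2 above, $\Var(F_n-F_n')\le\sum_e\E(D_e-D'_e)^2=o(n)$.
\end{proof}

\subsection{Proof of the concentration of the overlap}
\begin{proof}[Proof of Theorem \ref{thm:overlap}]
Given the weights, choose $s\in[-1,1]^E$ to maximize $\mu(|Y_s|)$, where $Y_s=\sum_es_e(\ind_{e\in\pi}-p_e)$. Fix $\Theta$. Let $\mu'=\mu(\cdot\mid Y_s\ge0)$ if $\mu(Y_s\ge0)\ge1/\Theta$, and let $\mu'=\mu$ otherwise. Since $\mu(Y_s)=0$ and $|Y_s|\le2m$,
\[
\mu(|Y_s|)=2\mu(Y_s\vee0)\le4m/\Theta+2\sum_e|\mu'_e-p_e|.
\]
By Proposition \ref{prop:stab} for $\mu'$ and for $\mu$, the last sum has expectation $o(n)$. Letting $\Theta\to\infty$ gives $\E\sup_s\mu(|Y_s|)=o(n)$.

Apply this with $s_e=\ind_{e\in\pi'}$, and then to $\pi'$ with $s_e=p_e$. We get $|\pi\cap\pi'|=\sum_ep_e^2+o(n)$ in $L^1$. By Lemma \ref{lem:local} and local convergence, $n^{-1}\sum_ep_e^2$ converges in $L^1$ to
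\[
\varrho=\lim_{K\to\infty}\frac12\,\E\sum_{e\ni o}q_e^2.
\]
By \eqref{eq:cost}, $\E\sum_{e\ni o}q_e\to k$. If $T=0$, then $q_e^2=q_e$ and $\varrho=k/2$. If $T>0$, Lemma \ref{lem:tight} keeps the marginal of the lightest edge at $o$ away from $0$ and $1$ with probability at least $1/2$, uniformly in large $K$. Hence $0<\varrho<k/2$.
\end{proof}

\section{Closing remarks and further work}\label{sec:close}
\subsection{Intermediate temperatures}
Together with \cite{DT}, our results leave open the window $1\ll\beta\ll n^{1/\kappa}$. There $T_n\to\infty$, the Gibbs measure spreads over a growing number of edges at each vertex, and the constants in Lemma \ref{lem:mom} are no longer uniform. We expect Gaussian fluctuations, with $\Var\log Z(\beta)$ of order $\beta^\kappa$.

\subsection{Constants and rates}
The proof gives $\sigma^2$ as a limit of expectations on Galton--Watson trees. We have a closed form only for $(k,\kappa,T)=(1,1,0)$, and it would be interesting to find one for the TSP. We obtain no rate of convergence. Centering the optimal tour at its limiting value would require $\E M_n$ up to $o(n^{-1/2})$, which our argument does not provide.

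\end{document}
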